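\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Pc}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cut}{cut}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Consistent resampling under network dependence based on tapered multipliers: the exact condition and the optimal rate}

\bigskip\bigskip
{\large\bf Abstract}
\end{center}
For observations whose dependence is described by an arbitrary weighted network, we determine up to constant factors how accurately block, cluster, subsampling and multiplier schemes can estimate the distribution of the sample mean. The best rate is the value of an explicit convex program, and it is attained by dependent multipliers obtained from a spectral taper. A consistent scheme exists if and only if the network can be cut into pieces of size $o(n)$ by removing edges of total weight $o(n)$. This condition fails for expanders, supercritical Erd\H{o}s--R\'enyi graphs and small worlds. In high dimensions, the lower bound persists even if the weights depend on the data in an arbitrary way.

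\section{Introduction}

Firms, households and regions are linked by networks, and observations on linked units tend to be dependent. Critical values must then be computed from a single realization of the whole network. For time series, this is achieved by the block bootstrap (K\"unsch, 1989) or by serially dependent multipliers (B\"uhlmann, 1993; Shao, 2010), and tapering improves the accuracy (Paparoditis and Politis, 2001). B\"ucher and Ruppert (2013) develop the multiplier technique for the empirical copula process. Their multipliers are moving averages of independent variables. Close observations thus receive almost the same weight, distant ones receive independent weights, and no block boundary is fixed in advance.

Extensions to networks have remained partial. Kojevnikov et al.\ (2021) prove consistency of a heteroskedasticity and autocorrelation consistent (HAC) variance estimator, but its kernel matrix need not be positive semidefinite and so cannot in general serve as the covariance of multipliers. Conley et al.\ (2023) construct multipliers from positive semidefinite kernels of a spatial distance. Kojevnikov (2021) proposes a block bootstrap and a multiplier bootstrap built from graph balls, and needs the balls around neighbours to overlap almost completely. Leung (2023) shows that cluster-robust methods require clusters of low conductance. Leung and Loupos (2022) report that the available positive semidefinite kernels control size poorly. Gao and Ding (2023) obtain conservative inference from the positive part of the kernel matrix. For high-dimensional data, Sasaki and Zheng (2026) mention the option of discarding the negative eigenvalues of the HAC matrix. To our knowledge, it has not been known whether these difficulties come from the particular constructions or from resampling itself. Which networks admit a consistent bootstrap, and how should it be built?

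The present paper answers both questions. We take over the idea of tapered dependent multipliers and let a convex program choose the taper. Its value $R$ bounds the error of the resulting bootstrap. Its dual solution yields two Gaussian laws such that every resampling scheme with data-independent weights errs by at least $R/100$ on one of them. Hence the tapered multipliers are rate-optimal on every network. We then characterize $R\to0$ by a cutting property and extend the lower bound to data-dependent weights in high dimensions.

Several ingredients are borrowed. For time series, optimal positive semidefinite kernels are treated by Andrews (1991), and our taper reduces to a discrete version of his quadratic spectral window. The role of sparse cuts for cluster methods is due to Leung (2023); what is new here is that no other weighting avoids them. We also use the hyperplane rounding of Goemans and Williamson (1995), and a sprinkling argument of the type found in Luczak and McDiarmid (2001) and Krivelevich et al.\ (2015).

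Section~2 introduces the multipliers and establishes their optimality. Section~3 identifies the networks on which resampling is consistent, first for fixed and then for data-dependent weights. Section~4 concludes, and Appendix~A contains all proofs.

\section{Inference based on network dependent observations}

We first fix the model, then describe the resampling techniques and finally compare them. For matrices we write $\langle B,B'\rangle=\tr(B^\top B')$, $\|B\|_F$ for the Frobenius norm and $\|B\|$ for the operator norm. The order $\preceq$ is the semidefinite one, and $B_+$ is the symmetric matrix $B$ with its negative eigenvalues set to zero. Throughout, $n\ge2$.

\subsection{The model}

A \emph{network} is a known symmetric $n\times n$ matrix $W=(w_{ij})$ with $w_{ij}\ge0$, $w_{ii}=0$ and $\sum_jw_{ij}\le1$. Its Laplacian $L=\operatorname{diag}(\sum_jw_{ij})-W$ has eigenvalues $0=\lambda_1\le\dots\le\lambda_n\le2$. We observe $X=(X_1,\dots,X_n)^\top$, with real entries having a common mean $\mu$, and seek the distribution of
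\[
S_n=\frac1{\sqrt n}\sum_{i=1}^n(X_i-\mu),\qquad \sigma^2=\Var S_n .
\]
For $M\ge2$, let $\Pc(W,M)$ be the set of laws $P$ of $X$ with the following properties.

\medskip\noindent
\textbf{A1} $\Var X_i\le M$ and $|\Cov(X_i,X_j)|\le Mw_{ij}$ for all $i\ne j$.

\noindent
\textbf{A2} The fourth cumulants exist and $\sum_{i,j,k,l}|\operatorname{cum}(X_i,X_j,X_k,X_l)|\le Mn$.

\noindent
\textbf{A3} $\sigma^2\ge1/M$.
\medskip

The error of the normal approximation is denoted by $\delta(P)=\sup_x|P(S_n\le x)-\Phi(x/\sigma)|$.

\begin{example}\label{ex:model}
i) A graph $G$ is a \emph{dependency graph} if disjoint sets of observations with no edge between them are independent. Let $G$ have adjacency matrix $A$ and degrees at most $\Delta$, and put $W=A/\Delta$. If $\EE(X_i-\mu)^4\le M_0$ and $\sigma^2\ge1/M_0$, then \textbf{A1}--\textbf{A3} hold and $\delta(P)\le Cn^{-1/2}$, with $M$ and $C$ depending only on $\Delta$ and $M_0$. The last bound is Theorem~2.7 of Chen and Shao (2004).

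ii) If covariances are bounded by $\theta_r$ at graph distance $r$, take $w_{ij}$ proportional to $\theta_{\operatorname{dist}(i,j)}$. Kojevnikov et al.\ (2021) give conditions for $\delta(P)\to0$ in this setting.

iii) For a graph with arbitrary degrees $d_i$, one may take $w_{ij}=A_{ij}/\max(d_i,d_j,1)$.
\end{example}

\subsection{Resampling techniques}

\subsubsection{Linear resampling schemes}

A \emph{linear resampling scheme} is a random vector $\xi\in\R^n$ that is independent of the data. It produces the replicate
\[
S_n^*=\frac1{\sqrt n}\sum_{i=1}^n\xi_iX_i .
\]
The law of $\xi$ may depend on $W$ in any way, and no moments are required. Centring and rescaling can be absorbed into $\xi$. The definition therefore covers block and cluster bootstraps, subsampling, the delete-$d$ jackknife and all wild bootstraps, provided that their tuning parameters do not depend on $X$. With $\PP^*$ denoting probability given the data, the error of a scheme is
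\[
e(P)=\Big\{\EE_P\sup_x\big|\PP^*(S_n^*\le x)-P(S_n\le x)\big|^2\Big\}^{1/2}.
\]

\subsubsection{The tapered multiplier bootstrap}

Let $\Kc_n$ be the set of $n\times n$ correlation matrices. For $K\in\Kc_n$ and independent standard normal variables $\zeta_1,\dots,\zeta_n$, define
\begin{equation}\label{eq:mult}
\xi_i=\sum_{j=1}^n(K^{1/2})_{ij}\zeta_j,\qquad S_n^*=\frac1{\sqrt n}\sum_{i=1}^n\xi_i(X_i-\bar X).
\end{equation}
This is the moving average construction of B\"ucher and Ruppert (2013), with $K^{1/2}$ in the role of the kernel. Given the data, $S_n^*$ is centred normal with a variance that we call $\widehat\sigma_K^2$. Neighbours should have nearly equal multipliers, while most pairs should have nearly uncorrelated ones. The two demands are measured by the two terms of
\[
r(K)=\frac1n\sum_{i,j}w_{ij}(1-K_{ij})+\frac1n\|K\|_F=\frac{\langle L,K\rangle+\|K\|_F}{n}.
\]

\begin{theorem}\label{th:upper}
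For all $K\in\Kc_n$ and $P\in\Pc(W,M)$, the scheme \eqref{eq:mult} satisfies
\[
\{\EE_P(\widehat\sigma_K^2-\sigma^2)^2\}^{1/2}\le8M\,r(K),\qquad e(P)\le8M^2r(K)+\delta(P).
\]
\end{theorem}

We therefore set
\[
R=R(W)=\min_{K\in\Kc_n}r(K).
\]
Every $K\in\Kc_n$ has $\|K\|_F\ge\sqrt n$, and the matrix $J$ of ones has $r(J)=1$. Thus $n^{-1/2}\le R\le1$. The next result describes the minimizer.

\begin{proposition}\label{pr:dual}
The function $r$ has a unique minimizer $K^\circ$ on $\Kc_n$. Put $N=K^\circ/\|K^\circ\|_F$.
\begin{enumerate}
\item[(i)] There is a diagonal matrix $D\succeq0$ with $N=(D-L)_+$ and $\tr D=nR$.
\item[(ii)] $K^\circ$ is the correlation matrix nearest to $\|K^\circ\|_F\,W$ in the Frobenius norm.
\item[(iii)] If $t>0$ solves $\sum_k(t-\lambda_k)_+^2=1$, then $R\ge t$. If $W$ is invariant under a transitive group of permutations, then $R=t$ and $N=(tI-L)_+$.
\end{enumerate}
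\end{proposition}

By (i), the optimal multipliers keep the low frequencies of $L-D$ and taper them linearly to zero. We call \eqref{eq:mult} with $K=K^\circ$ the \emph{tapered multiplier bootstrap}. It is carried out in three steps.
\begin{enumerate}
\item Minimize $r$ over $\Kc_n$. This convex problem involves $W$ only. By (ii), it reduces to a one-parameter family of nearest correlation matrix problems (Higham, 2002).
\item Draw multipliers from $\Nc(0,K^\circ)$ repeatedly and compute $S_n^*$ for each draw.
\item Use the quantiles of the replicates as critical values.
\end{enumerate}

\subsection{Optimality}

With $D$ as in Proposition~\ref{pr:dual}, consider the laws
\[
P_0=\Nc(0,I),\qquad P_1=\Nc(0,\Gamma_1),\quad \Gamma_1=I+\tfrac14(D-L).
\]
Since $-2I\preceq D-L\preceq N\preceq I$, the eigenvalues of $\Gamma_1$ lie in $[1/2,5/4]$. Its off-diagonal entries are $w_{ij}/4$, and $\sigma^2=1+R/4$ under $P_1$. Both laws belong to $\Pc(W,2)$ and have $\delta=0$. The central result of this section is the following lower bound.

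\begin{theorem}\label{th:lower}
On every network, every linear resampling scheme satisfies
\[
\max\{e(P_0),e(P_1)\}\ge R/100 .
\]
Moreover, every variance estimator $\widehat v$ that is a convex function of $X$, in particular every positive semidefinite quadratic form, has root mean squared error at least $R/9$ under $P_0$ or under $P_1$.
\end{theorem}

Since $R\ge n^{-1/2}$, Theorems~\ref{th:upper} and~\ref{th:lower} give
\[
\frac{R(W)}{100}\le\inf_{\xi}\ \sup_{P\in\Pc(W,M),\ \delta(P)\le Mn^{-1/2}}e(P)\le9M^2R(W)
\]
for every $n$ and every $W$. In the same way, the minimax error over the class in Example~\ref{ex:model}~i), with $M_0\ge5$, is of exact order $R$.

\begin{example}[Lattices and time series]
Let $W=A/(2d)$ on the $d$-dimensional discrete torus with $n$ vertices. For $t\le1$, the number of eigenvalues below $t$ is of order $1+nt^{d/2}$. Proposition~\ref{pr:dual}(iii) gives $R\asymp n^{-2/(d+4)}$. For $d=1$, the spectrum of $K^\circ$ is proportional to $(R-1+\cos\omega)_+$, a discrete quadratic spectral window. Removing one edge changes $R$ by at most $2/n$. Hence no linear scheme improves on $n^{-2/5}$ uniformly over $1$-dependent Gaussian time series. The triangular kernel of B\"ucher and Ruppert (2013) with block length $l$ has $r(K)=O(l^{-2}+\sqrt{l/n})$. With normal innovations and $l\asymp n^{1/5}$, it is therefore rate-optimal among all linear schemes.
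\end{example}

\begin{example}[Expanders]
Proposition~\ref{pr:dual}(iii) implies $R\ge\min(\lambda_{k+1},k^{-1/2})$ for every $k<n$. For a random $d$-regular graph with $d\ge3$ and $W=A/d$, Friedman (2008) shows that $\lambda_2\ge1-2\sqrt{d-1}/d-o_\PP(1)$. The error of every linear scheme then stays bounded away from zero.
\end{example}

\section{Networks that admit a consistent bootstrap}

This section translates $R\to0$ into a geometric property. We begin with linear schemes and afterwards allow the weights to be chosen in view of the data.

\subsection{Weights that do not depend on the data}

For a partition $\pi=\{V_1,V_2,\dots\}$ of the vertices, let $\cut(\pi)$ be the sum of $w_{ij}$ over ordered pairs lying in different cells. Define
\[
Q(W)=\frac1n\min_\pi\Big\{\cut(\pi)+\Big(\sum_a|V_a|^2\Big)^{1/2}\Big\}.
\]
We call a sequence $(W_n)$ \emph{fragmentable} if there are partitions with $\cut(\pi_n)=o(n)$ and $\max_a|V_a|=o(n)$. The cells may be arbitrarily irregular.

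\begin{theorem}\label{th:iff}
Every network satisfies
\begin{equation}\label{eq:round}
R\le Q\le3\sqrt R\,\log(e/R).
\end{equation}
Fix $M\ge2$ and $0\le\delta_n\to0$, and let $\Pc_n=\{P\in\Pc(W_n,M):\delta(P)\le\delta_n\}$. The following are equivalent.
\begin{enumerate}
\item[(a)] Some sequence of linear resampling schemes satisfies $\sup_{P\in\Pc_n}e(P)\to0$.
\item[(b)] The tapered multiplier bootstrap satisfies $\sup_{P\in\Pc_n}e(P)\to0$.
\item[(c)] There are matrices $T_n\succeq0$ with $\sup_{P\in\Pc_n}\EE_P(X^\top T_nX-\sigma^2)^2\to0$.
\item[(d)] $R(W_n)\to0$.
\item[(e)] $(W_n)$ is fragmentable.
\end{enumerate}
\end{theorem}

Tapering can thus improve the rate of cluster multipliers, but it cannot enlarge the class of networks. On the cycle, for instance, $Q\asymp n^{-1/3}$ while $R\asymp n^{-2/5}$.

\begin{remark}
Planar graphs of bounded degree are fragmentable, by repeated use of the separator theorem of Lipton and Tarjan (1979). This includes trees, on which multipliers built from balls can fail. In a complete binary tree and for any positive radius below the depth, the ball around the parent of a leaf is at least $4/3$ times as large as the ball around the leaf. Multipliers with covariances proportional to the overlap of balls then do not even have asymptotically constant variance.
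\end{remark}

A small proportion of random links is enough to destroy fragmentability. Let $\mathbb G(n,b/n)$ denote the Erd\H{o}s--R\'enyi graph with edge probability $b/n$.

\begin{proposition}\label{pr:random}
Let $a,b,C>0$. Suppose that $G_n$ contains the union of a graph $G_n^0$ and an independent $\mathbb G(n,b/n)$. Suppose also that, with probability tending to one, $G_n^0$ has a connected component with at least $an$ vertices and the degrees of $G_n$ satisfy $\sum_id_i^2\le Cn$. Let $W_n$ be as in Example~\ref{ex:model}~iii). Then there is $c>0$ with $\PP\{R(W_n)\ge c\}\to1$.
\end{proposition}

The proposition applies to any connected graph of bounded degree with random shortcuts added, which includes small-world models. Splitting the edge probability in two shows that it also applies to $\mathbb G(n,b/n)$ for every $b>1$. On these networks no linear scheme is consistent, even for Gaussian observations that have $G_n$ as a dependency graph.

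\subsection{The general case: data-dependent weights}

For a scalar mean, Theorem~\ref{th:lower} can be circumvented. On a dependency graph of bounded degree, one may rescale the replicates by the HAC estimator, or simply use that estimator with normal quantiles. Resampling matters most when many means are estimated jointly, and we now show that this escape is then closed.

Let $X_1,\dots,X_n$ take values in $\R^p$, and define $S_n$ and $S_n^*$ as before. For a probability measure $\nu$ on $\R^n$, put
\[
\rho(\nu)=\sup_B\big|\nu\{\xi:S_n^*\in B\}-\PP(S_n\in B)\big|,
\]
where $B$ runs through all products of $p$ intervals. Consider the $n\times p$ data matrix with independent columns, of which $\lfloor p/2\rfloor$ have law $P_1$ and the others have law $P_0$.

\begin{theorem}\label{th:high}
There is a universal constant $C$ such that, for every network and every $p\ge2$, the following holds for these data with probability at least $1-e^{-n}$. Simultaneously for all probability measures $\nu$ on $\R^n$,
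\[
\rho(\nu)\ge\frac{R(W)}{60}-C\sqrt{\frac np}.
\]
\end{theorem}

Because $\nu$ may be chosen after the data are seen, the theorem covers every procedure whose replicates lie in the linear span of the observations. Examples are data-driven block lengths, estimated clusters, and Gaussian simulation from a HAC matrix whose negative eigenvalues have been set to zero. If $p/n\to\infty$ and the networks are not fragmentable, none of these procedures is consistent over rectangles. Some condition on $p/n$ is necessary: for $p\le n$ the observations span $\R^p$, and $\inf_\nu\rho(\nu)=0$.

The next result supplies a matching upper bound and a remedy for the remaining networks. Write $\Sigma=\Cov(S_n)$, and let $|\cdot|_\infty$ be the largest absolute entry of a matrix.

\begin{proposition}\label{pr:high}
Let $p\ge3$. Suppose that $X_1,\dots,X_n$ have common mean $\mu$ and a dependency graph with degrees at most $\Delta$, and put $W=A/\Delta$. Assume $\|X_{ia}-\mu_a\|_q\le M\sqrt q$ for all $i$, $a$ and $q\ge2$. Let $\widehat\Sigma$ be the conditional covariance of the tapered multiplier replicate. Let $\widetilde\Sigma$ be a positive semidefinite matrix nearest in $|\cdot|_\infty$ to the HAC matrix
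\[
\frac1n\sum_{i,j}(I+A)_{ij}(X_i-\bar X)(X_j-\bar X)^\top .
\]
Then, with $C$ depending only on $\Delta$ and $M$,
\[
\EE|\widehat\Sigma-\Sigma|_\infty\le CR\log^2p,\qquad \EE|\widetilde\Sigma-\Sigma|_\infty\le Cn^{-1/2}\log^2p .
\]
\end{proposition}

\begin{remark}
Suppose that the eigenvalues of $\Sigma$ are bounded below and its diagonal is bounded above. By Theorem~1.1 of Fang and Koike (2021), the laws $\Nc(0,\Sigma')$ and $\Nc(0,\Sigma)$ then differ on rectangles by at most $C\epsilon(1\vee|\log\epsilon|)\log p$, where $\epsilon=|\Sigma'-\Sigma|_\infty$. For Gaussian data, the tapered multiplier bootstrap therefore has error $O_\PP(R\log^3p\,\log n)$. So Theorem~\ref{th:high} is sharp up to logarithms on graphs of bounded degree, once $p$ exceeds a large multiple of $n/R^2$. The projection defining $\widetilde\Sigma$ is that of Datta and Zou (2017). Simulating from $\Nc(0,\widetilde\Sigma)$ achieves $n^{-1/2}$ up to logarithms on every such graph. It can do so because its draws need not lie in the span of the data.
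\end{remark}

\section{Conclusion}

A single number $R(W)$ governs resampling on a network. Tapered multipliers attain it, no linear scheme improves on its order, and it tends to zero exactly for fragmentable networks. In high dimensions, the same obstruction applies to every reweighting of the data. The lower bounds concern estimation of the distribution. They do not exclude conservative inference or Studentization in fixed dimension, and Theorem~\ref{th:high} does not exclude calibration of one particular functional. The bounds in Theorems~\ref{th:upper}, \ref{th:lower} and~\ref{th:high} hold for every sample size, but their constants have not been optimized, and no simulation study has been carried out.

\appendix
\section{Proofs}

Let $\Pi=J/n$ and $H=I-\Pi$. For any matrix $T$ we have $T-HTH=\Pi T+HT\Pi$. Both terms have rank at most one and norm at most $\|T\|$. Hence, for every matrix $\Gamma$,
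\begin{equation}\label{eq:centre}
|\langle T-HTH,\Gamma\rangle|\le2\|T\|\,\|\Gamma\|,\qquad \|HTH\|_F\le\|T\|_F .
\end{equation}
We also use the function $\psi(v)=\PP(\sqrt v\,|\zeta_1|\le1)$, $v\ge0$. It is decreasing, with $-\psi'(v)=v^{-3/2}\phi(v^{-1/2})$ for $v>0$, where $\phi$ is the standard normal density. This expression is at least $0.191$ on $[1,5/4]$, and $-v\psi'(v)\le\phi(1)<1/4$ for all $v>0$. Consequently,
\begin{equation}\label{eq:psi}
\psi(1)-\psi(1+R/4)\ge R/21,\qquad \psi\{v(1+y)\}\ge\psi(v)-y/4\quad(v,y\ge0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
We may assume $\mu=0$. Let $\Gamma=\Cov(X)$ and $T=HKH$, so that $n\widehat\sigma_K^2=X^\top TX$ and $n\sigma^2=\langle J,\Gamma\rangle$. Bounding row sums by \textbf{A1} gives $\|\Gamma\|\le2M$. As $K_{ii}=1$ and $K_{ij}\le1$, \textbf{A1} and \eqref{eq:centre} yield
\[
n|\EE\widehat\sigma_K^2-\sigma^2|\le|\langle J-K,\Gamma\rangle|+|\langle K-T,\Gamma\rangle|\le M\langle L,K\rangle+4M\|K\|_F .
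\]
Write $K_{ij}=v_i^\top v_j$ with unit vectors $v_i$. Then $T_{ij}=(v_i-\bar v)^\top(v_j-\bar v)$, so $|T_{ij}|\le4$. By \textbf{A2}, $n\le\|K\|_F^2$ and $M\ge2$,
\begin{align*}
\Var(X^\top TX)&=2\tr(T\Gamma T\Gamma)+\sum_{i,j,k,l}T_{ij}T_{kl}\operatorname{cum}(X_i,X_j,X_k,X_l)\\
&\le8M^2\|K\|_F^2+16Mn\le16M^2\|K\|_F^2 .
\end{align*}
Adding bias and standard deviation proves the first claim.

The Kolmogorov distance between $\Nc(0,v)$ and $\Nc(0,1)$ is at most $|v-1|$. For $v\le1/2$ this holds because the distance never exceeds $1/2$. For $v\ge1/2$ it follows from $|\partial_v\Phi(x/\sqrt v)|\le\phi(1)/(2v)\le1$. Taking $v=\widehat\sigma_K^2/\sigma^2$ and using \textbf{A3} gives the second claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:dual}]
The set $\Kc_n$ is compact and convex. Distinct correlation matrices are not proportional, so $r$ is strictly convex on $\Kc_n$ and has a unique minimizer. The gradient of $nr$ at $K^\circ$ is $L+N$. Therefore $K^\circ$ also minimizes the linear function $\langle L+N,K\rangle$ over $\Kc_n$.

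(i) This semidefinite program and its dual are both strictly feasible. By strong duality (Vandenberghe and Boyd, 1996, Section~3), there is a diagonal $D$ with
\[
Z=L+N-D\succeq0,\qquad \langle Z,K^\circ\rangle=0 .
\]
The second relation implies $ZK^\circ=0$. Thus $D-L=N-Z$ is a difference of positive semidefinite matrices with product zero, whence $N=(D-L)_+$. Moreover,
\[
\tr D=\langle D,K^\circ\rangle=\langle L+N,K^\circ\rangle=nR .
\]
The diagonal entries of $ZK^\circ=0$ give $D_{ii}=\sum_jw_{ij}(1-K^\circ_{ij})+(NK^\circ)_{ii}\ge0$.

(ii) Let $\tau=\|K^\circ\|_F$. The matrices $\tau(L+N)$ and $K^\circ-\tau W$ differ only on the diagonal. So $K^\circ$ minimizes $\langle K^\circ-\tau W,K\rangle$ over $\Kc_n$, and this characterizes the projection of $\tau W$ onto $\Kc_n$.

(iii) Put $N'=(tI-L)_+$, so that $\|N'\|_F=1$. For $K\in\Kc_n$,
\[
nt=\langle tI-L,K\rangle+\langle L,K\rangle\le\langle N',K\rangle+\langle L,K\rangle\le nr(K).
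\]
Under transitive invariance, $N'$ has a constant positive diagonal. A positive multiple $K$ of $N'$ then belongs to $\Kc_n$ and turns both inequalities into equalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Introduce the auxiliary law $P_2=\Nc(0,\Gamma_2)$ with $\Gamma_2=I+N/4$, which need not belong to the model. Write $\EE_k$ for expectation under $P_k$. The argument rests on two facts. First, $\Gamma_1\preceq\Gamma_2$. Second, $P_2$ is close to $P_0$. Indeed, the eigenvalues $\beta_k$ of $N$ satisfy $\sum_k\beta_k^2=1$, so that
\[
\EE_0\Big(\frac{dP_2}{dP_0}\Big)^2=\prod_k\Big(1-\frac{\beta_k^2}{16}\Big)^{-1/2}\le\Big(\frac{16}{15}\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality, every statistic $g$ obeys
\begin{equation}\label{eq:cs}
\EE_2|g|\le1.02\,(\EE_0g^2)^{1/2}.
\end{equation}

Let $F=\PP^*(|S_n^*|\le1)$, regarded as a function of $X$. Conditioning on $\xi$ gives $\EE_kF=\EE\,\psi(\xi^\top\Gamma_k\xi/n)$ for $k=1,2$. Since $\psi$ decreases, $\EE_1F\ge\EE_2F$. The probabilities that two laws assign to an interval differ by at most twice their Kolmogorov distance. Applying this under $P_1$, and applying \eqref{eq:cs} to $g=F-\psi(1)$, we obtain
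\[
\psi(1+R/4)+2e(P_1)\ge\EE_1F\ge\EE_2F\ge\psi(1)-2.04\,e(P_0).
\]
By \eqref{eq:psi}, $4.04\max\{e(P_0),e(P_1)\}\ge R/21$, which implies the first claim.

Now let $\widehat v$ be convex, with finite root mean squared errors $e_0$ and $e_1$ under $P_0$ and $P_1$. A vector with law $P_2$ is the sum of a vector with law $P_1$ and an independent centred vector. Jensen's inequality and \eqref{eq:cs} give
\[
1+R/4-e_1\le\EE_1\widehat v\le\EE_2\widehat v\le1+1.02\,e_0 .
\]
Hence $\max(e_0,e_1)\ge R/9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:iff}]
For a partition $\pi$, let $K_{ij}$ indicate that $i$ and $j$ share a cell. Then $K\in\Kc_n$ and $nr(K)=\cut(\pi)+(\sum_a|V_a|^2)^{1/2}$. This proves $R\le Q$.

Conversely, draw $m=\lfloor2.5\log(1/R)\rfloor+1$ independent vectors from $\Nc(0,K^\circ)$. Place $i$ and $j$ in the same cell if their coordinates have equal signs in all $m$ draws. A single draw separates $i$ from $j$ with probability
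\[
\arccos(K^\circ_{ij})/\pi\le\{(1-K^\circ_{ij})/2\}^{1/2}.
\]
By the Cauchy--Schwarz inequality and $\sum_{i,j}w_{ij}\le n$, the expected cut is at most
\[
m\{n\langle L,K^\circ\rangle/2\}^{1/2}\le mn\sqrt{R/2}.
\]
A pair with $K_{ij}^\circ\le1/2$ shares a cell with probability at most $(2/3)^m\le R$. There are at most $4\|K^\circ\|_F^2\le4n^2R^2$ other ordered pairs. Therefore $\EE\sum_a|V_a|^2\le5n^2R$, and Jensen's inequality gives
\[
Q\le m\sqrt{R/2}+\sqrt{5R}\le3\sqrt R\log(e/R).
\]

Since $\max_a|V_a|^2\le\sum_a|V_a|^2\le n\max_a|V_a|$, statement (e) is equivalent to $Q(W_n)\to0$. By \eqref{eq:round} it is thus equivalent to (d). Theorem~\ref{th:upper} shows that (d) implies (b), and also (c) with $T_n=HK^\circ H/n$. Clearly (b) implies (a). Finally $P_0,P_1\in\Pc_n$, so each of (a) and (c) implies (d) by Theorem~\ref{th:lower}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:random}]
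Condition on $G_n^0$, and fix a tree in it whose vertex set $U$ has $m\ge an$ elements. Call $S\subset U$ balanced if $m/3\le|S|\le2m/3$. Put $\gamma=a^2b/9$, and choose $0<\eta\le\min(\gamma,1)$ with $\eta\log(e/\eta)<\gamma/4$.

A subset of $U$ is determined, up to complementation, by the tree edges leaving it. Hence at most $2(e/\eta)^{\eta n}$ subsets have $\eta n$ or fewer such edges. For a balanced $S$, the number of edges of $\mathbb G(n,b/n)$ between $S$ and $U\setminus S$ is binomial with mean at least $2\gamma n$. By Chernoff's bound, it is at most $\gamma n$ with probability at most $e^{-\gamma n/4}$. A union bound shows that, with probability tending to one, every balanced $S$ is joined to $U\setminus S$ by more than $\eta n$ edges of $G_n$.

Suppose that this event occurs and that $\sum_id_i^2\le Cn$. Let $\pi$ be a partition whose cells have at most $an/3$ vertices. Some union of cells meets $U$ in a balanced set, so $\pi$ cuts more than $\eta n$ edges. By the Cauchy--Schwarz inequality,
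\[
\eta^2n^2\le\cut(\pi)\sum_{\{i,j\}\text{ edge}}\max(d_i,d_j)\le\cut(\pi)\,Cn .
\]
Thus $Q(W_n)\ge\min(a/3,\eta^2/C)$, and \eqref{eq:round} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:high}]
Put $m=\lfloor p/2\rfloor$. Let $Y_1,\dots,Y_m$ be columns with law $P_0$ and $Z_1,\dots,Z_m$ the columns with law $P_1$. For $\xi\in\R^n$ write $u=\xi/|\xi|$ and $s_a(\xi)=\sgn(\xi^\top Y_a)$, with $u=0$ if $\xi=0$ and $\sgn0=0$.

Intersections of two half-spaces of $\R^n$ form a class of VC dimension $O(n)$. For a class of dimension $V$, the expected uniform deviation of $m$ independent observations is at most a universal multiple of $\sqrt{V/m}$ (Vershynin, 2018, Theorem~8.3.23). Combine this with the bounded differences inequality. For a universal $C_0\ge1$ and $\eta=C_0\sqrt{n/m}$, the following bounds then hold for all $\xi,\xi'\in\R^n$ with probability at least $1-3e^{-2n}\ge1-e^{-n}$:
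\begin{align}
\Big|\frac1m\sum_a\mathbf 1_{\{|\xi^\top Y_a|\le\sqrt n\}}-\psi(|\xi|^2/n)\Big|&\le\eta,\label{eq:vc1}\\
\Big|\frac1m\sum_a\mathbf 1_{\{|\xi^\top Z_a|\le\sqrt n\}}-\psi(\xi^\top\Gamma_1\xi/n)\Big|&\le\eta,\label{eq:vc2}\\
\Big|\frac1m\sum_as_a(\xi)s_a(\xi')-\frac2\pi\arcsin(u^\top u')\Big|&\le\eta.\label{eq:vc3}
\end{align}
For \eqref{eq:vc3}, note that a product of two signs is a signed sum of four indicators from the above class. We work on this event, fix $\nu$ and write $\rho=\rho(\nu)$.

The coordinates of $S_n$ are independent and symmetric. Considering the four open quadrants gives $|\int s_as_b\,d\nu|\le4\rho$ for $a\ne b$. Therefore
\[
\iint\Big\{\frac1m\sum_as_a(\xi)s_a(\xi')\Big\}^2d\nu(\xi)\,d\nu(\xi')=\frac1{m^2}\sum_{a,b}\Big(\int s_as_b\,d\nu\Big)^2\le16\rho^2+\frac1m .
\]
The matrix $U=\int uu^\top d\nu$ satisfies $\|U\|_F^2=\iint(u^\top u')^2\,d\nu\,d\nu$. By \eqref{eq:vc3}, the bound $|\arcsin x|\ge|x|$ and the triangle inequality in $L^2(\nu\otimes\nu)$, we get $(2/\pi)\|U\|_F\le4\rho+2\eta$. As $\|N\|_F=1$,
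\[
\int u^\top Nu\,d\nu=\langle N,U\rangle\le2\pi\rho+\pi\eta .
\]
Next, $\xi^\top\Gamma_1\xi\le|\xi|^2(1+u^\top Nu/4)$. The second part of \eqref{eq:psi} therefore gives
\[
\int\psi(\xi^\top\Gamma_1\xi/n)\,d\nu\ge\int\psi(|\xi|^2/n)\,d\nu-\frac{2\pi\rho+\pi\eta}{16}.
\]
By \eqref{eq:vc2} and the definition of $\rho$, the left-hand side is at most $\psi(1+R/4)+\rho+\eta$. By \eqref{eq:vc1}, the integral on the right is at least $\psi(1)-\rho-\eta$. The first part of \eqref{eq:psi} now yields $R/21\le2.4\rho+2.2\eta$. Hence $\rho\ge R/60-\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:high}]
Assume $\mu=0$, and let $Y$ and $Z$ be two columns of the data matrix, possibly equal. We first show that, for every matrix $T$ and every $q\ge2$,
\begin{equation}\label{eq:chaos}
\|Y^\top TZ-\EE Y^\top TZ\|_q\le Cq^2\|T\|_F .
\end{equation}
Colour the vertices with $\Delta^2+1$ colours so that distinct vertices at distance at most two have different colours. It suffices to treat the part of the sum in which $i$ has a fixed colour $s$ and $j$ has a fixed colour $t$. Each connected component $g$ of the graph induced on these colours contains at most one vertex of either colour. The data on different components are mutually independent. Order the components. Let $Y_g$ and $Z_g$ be the entries at the vertices of colours $s$ and $t$ in $g$, or zero if there is no such vertex, and index $T$ accordingly. The centred sum equals
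\[
\sum_gT_{gg}(Y_gZ_g-\EE Y_gZ_g)+\sum_gY_g\sum_{h<g}T_{gh}Z_h+\sum_hZ_h\sum_{g<h}T_{gh}Y_g .
\]
Each of the three terms is a sum of martingale differences. Such differences satisfy $\|\sum_k\Delta_k\|_q^2\le(q-1)\sum_k\|\Delta_k\|_q^2$ (Rio, 2009, Theorem~2.1). We apply this once to the first term. We apply it to both the outer and the inner sum of the other two, using that the outer factor is independent of the inner sum. This proves \eqref{eq:chaos}. Taking $q=2\log p$ bounds the expected maximum over all $p^2$ pairs of columns by $C\|T\|_F\log^2p$.

The matrix $\Gamma=\EE YZ^\top$ has bounded entries, supported on the diagonal and the edges, so $\|\Gamma\|\le C$. The corresponding entry of $n\Sigma$ equals $\langle J,\Gamma\rangle=\langle I+A,\Gamma\rangle$.

For $\widehat\Sigma$, take $T=HK^\circ H$. As in the proof of Theorem~\ref{th:upper}, the bias of each entry is at most $CR$, and $\|T\|_F\le nR$. This gives the first bound.

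For the HAC matrix, take $T=H(I+A)H$. By \eqref{eq:centre}, its bias is at most $C/n$ and $\|T\|_F\le\{(\Delta+1)n\}^{1/2}$. Since $\Sigma\succeq0$, the matrix $\widetilde\Sigma$ is at least as close to the HAC matrix as $\Sigma$ is. The projection therefore at most doubles the error, which gives the second bound.
\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item Andrews, D.W.K. (1991). Heteroskedasticity and autocorrelation consistent covariance matrix estimation. \emph{Econometrica} 59, 817--858.
\item B\"ucher, A., Ruppert, M. (2013). Consistent testing for a constant copula under strong mixing based on the tapered block multiplier technique. \emph{J. Multivariate Anal.} 116, 208--229.
\item B\"uhlmann, P. (1993). \emph{The blockwise bootstrap in time series and empirical processes}. PhD thesis, ETH Z\"urich.
\item Chen, L.H.Y., Shao, Q.-M. (2004). Normal approximation under local dependence. \emph{Ann. Probab.} 32, 1985--2028.
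\item Conley, T.G., Gon\c{c}alves, S., Kim, M.S., Perron, B. (2023). Bootstrap inference under cross-sectional dependence. \emph{Quant. Econ.} 14, 511--569.
\item Datta, A., Zou, H. (2017). CoCoLasso for high-dimensional error-in-variables regression. \emph{Ann. Statist.} 45, 2400--2426.
\item Fang, X., Koike, Y. (2021). High-dimensional central limit theorems by Stein's method. \emph{Ann. Appl. Probab.} 31, 1660--1686.
\item Friedman, J. (2008). A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195.
\item Gao, M., Ding, P. (2023). Causal inference in network experiments: regression-based analysis and design-based properties. arXiv:2309.07476.
\item Goemans, M.X., Williamson, D.P. (1995). Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM} 42, 1115--1145.
\item Higham, N.J. (2002). Computing the nearest correlation matrix---a problem from finance. \emph{IMA J. Numer. Anal.} 22, 329--343.
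\item Kojevnikov, D. (2021). The bootstrap for network dependent processes. arXiv:2101.12312.
\item Kojevnikov, D., Marmer, V., Song, K. (2021). Limit theorems for network dependent random variables. \emph{J. Econometrics} 222, 882--908.
\item Krivelevich, M., Reichman, D., Samotij, W. (2015). Smoothed analysis on connected graphs. \emph{SIAM J. Discrete Math.} 29, 1654--1669.
\item K\"unsch, H.R. (1989). The jackknife and the bootstrap for general stationary observations. \emph{Ann. Statist.} 17, 1217--1241.
\item Leung, M.P. (2023). Network cluster-robust inference. \emph{Econometrica} 91, 641--667.
\item Leung, M.P., Loupos, P. (2022). Graph neural networks for causal inference under network confounding. arXiv:2211.07823.
\item Lipton, R.J., Tarjan, R.E. (1979). A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.} 36, 177--189.
\item Luczak, M.J., McDiarmid, C. (2001). Bisecting sparse random graphs. \emph{Random Structures Algorithms} 18, 31--38.
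\item Paparoditis, E., Politis, D.N. (2001). Tapered block bootstrap. \emph{Biometrika} 88, 1105--1119.
\item Rio, E. (2009). Moment inequalities for sums of dependent random variables under projective conditions. \emph{J. Theoret. Probab.} 22, 146--163.
\item Sasaki, Y., Zheng, B. (2026). Inference for high-dimensional network data. arXiv:2608.26522.
\item Shao, X. (2010). The dependent wild bootstrap. \emph{J. Amer. Statist. Assoc.} 105, 218--235.
\item Vandenberghe, L., Boyd, S. (1996). Semidefinite programming. \emph{SIAM Rev.} 38, 49--95.
\item Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.
\end{list}

\end{document}
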